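# Embedded Constant Mean Curvature Tori and Annuli in $\mathbb S^2\times\mathbb R$ and $\mathbb H^2\times\mathbb R$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the embedded tori of constant mean curvature $H$ in $\mathbb S^2\times\mathbb R$. They are the rotational tori and the unduloidal tori of Manzano and Torralbo. In particular, for $0<H\le \frac12$ there is exactly one. We also prove that every properly embedded annulus with $H>0$ in $\mathbb S^2\times\mathbb R$, or with $H>\frac12$ in $\mathbb H^2\times\mathbb R$, belongs to an explicit two-parameter family of periodic Delaunay surfaces. The proofs rest on a two-point maximum principle adapted to the Abresch–Rosenberg differential.

## 1 Introduction

By a theorem of Korevaar, Kusner and Solomon [KKS], which builds on work of Meeks [Me], a properly embedded annulus of nonzero constant mean curvature in $\mathbb R^3$ is a Delaunay surface (see [KKMS] for $\mathbb H^3$). The compact counterpart in $\mathbb S^3$ came much later. Brendle [Br] proved Lawson's conjecture that the Clifford torus is the only embedded minimal torus. Andrews and Li [AL] then showed that all embedded constant mean curvature tori are rotational. Both proofs compare the surface with its inscribed round balls, following [An].

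In the homogeneous manifolds $\mathbb E(\kappa,\tau)$, the local theory is well developed. Abresch and Rosenberg [AR] found a holomorphic quadratic differential $Q$ and classified the spheres. Daniel [Da] obtained compatibility equations and a Lawson type correspondence. Nakad and Roth [NR] encoded these equations in one $\mathrm{Spin}^c$ Dirac equation. The global question is which solutions give embedded surfaces; see the survey [FM].

For the product spaces, the known answers are the following. Rotational unduloids were described in [HH, PR], and $\mathbb S^2\times\mathbb R$ contains an embedded rotational torus for each $H>0$. Manzano and Torralbo [MT1] constructed unduloids along horizontal geodesics, which have no continuous symmetry in general. Some of them close up to embedded tori in $\mathbb S^2\times\mathbb R$. They also found closed embedded examples of higher genus [MT2]. On the side of uniqueness, Hauswirth, Kilian and Schmidt [HKS] classified the properly embedded *minimal* annuli of $\mathbb S^2\times\mathbb R$. Mazet [Ma] proved that a properly embedded surface of finite topology inside a *vertical* cylinder of $\mathbb H^2\times\mathbb R$ is rotational. To our knowledge, the classification of embedded tori, and of properly embedded annuli with $H\neq0$, has remained open.

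This paper solves both problems when $4H^2+\kappa>0$. We show that the known tori are the only embedded ones in $\mathbb S^2\times\mathbb R$ (see Theorem 2). This is the analogue of the theorems of Brendle and Andrews–Li. We then show that every properly embedded annulus belongs to a family $\mathcal D(\theta,k_0)$, which joins the rotational unduloids to the horizontal ones (see Theorem 3). No assumption is made on its curvature or on its ends. This is the analogue of the theorem of Korevaar, Kusner and Solomon.

The new ingredient is a family of balls which replaces the round ones. Let $a\,g=|Q|$, where $g$ is the induced metric, and let $J\ge a$ measure the largest inscribed ball of this family at each point. We prove that, in the viscosity sense on $\{J>a\}$,
$$\Delta\log J\ \ge\ 2K+2H\Big(J-\frac{a^2}{J}\Big),\tag{1}$$
where $K$ is the Gauss curvature. On a torus or an annulus this forces $J=a$ (see Theorem 1), and the compatibility equations can then be integrated. The two-point method is that of [An, Br, AL]. Our study of the ends adapts the linking and flux arguments of [Me, KKS] and Ilmanen's local Gauss–Bonnet estimate [Il]. We do not treat the case $\tau\ne0$ or surfaces of higher genus.

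## 2 Preliminaries

In this section we fix the notation and state the known results that we use.

### 2.1 Basic facts about $\mathbb M\times\mathbb R$ and its surfaces

Let $\kappa=\pm1$. We view $\mathbb M=\mathbb S^2$ or $\mathbb H^2$ inside $\{\langle\mathbf x,\mathbf x\rangle=\kappa\}$ in $\mathbb R^3$ or $\mathbb R^{2,1}$. Points of $\mathbb M\times\mathbb R=\mathbb E(\kappa,0)$ are written $(\mathbf x,h)$. The metric is $\bar g$, the connection is $\bar\nabla$, and $\xi=\partial_h$. Throughout,
$$H>0,\qquad 4H^2+\kappa>0,\qquad c=\frac{\kappa}{2H},\qquad \beta=\kappa+c^2 .$$
Thus $\beta$ has the sign of $\kappa$, and $4H+2c>0$.

An *$H$-surface* is a connected surface $\Sigma$ with unit normal $N$ whose shape operator $A=-\bar\nabla N$ has trace $2H$. Writing $\xi=T+\nu N$, we have $|T|^2+\nu^2=1$ and
$$K=\det A+\kappa\nu^2,\qquad \operatorname{div}A=\kappa\nu T,\qquad \nabla T=\nu A,\qquad \nabla\nu=-AT.\tag{2}$$
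Conversely, on a simply connected surface, data satisfying these equations come from an immersion, which is unique up to isometry [Da]. We decompose
$$A=m\,\mathrm{Id}+S+c\,T\otimes T,\qquad m=H-\frac c2|T|^2.\tag{3}$$
The tensor $S$ is trace-free, with eigenvalues $\pm a$, $a\geq0$. Given the third equation of (2), the second is equivalent to $\operatorname{div}S=0$. Hence $S=\operatorname{Re}Q$ for a holomorphic quadratic differential $Q$, the Abresch–Rosenberg differential. Where $a>0$, the metric $|Q|=a\,g$ is flat, so $\Delta\log a=2K$.

### 2.2 Spheres and height estimates

We use three known facts.

**(F1)** There is an embedded rotational $H$-sphere, and it is the only complete $H$-surface with $Q\equiv0$ [AR].

The other two concern $\kappa=-1$ and hold for a constant $R=R(H)$. We take $R>1$ and larger than the diameter of the $H$-sphere.

**(F2)** A compact embedded $H$-surface with boundary in a horizontal slice [AEG], or in a vertical plane [EGR], stays within distance $R$ of that slice or plane.

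**(F3)** Let $E\cong\mathbb S^1\times[0,\infty)$ be a properly embedded $H$-surface. If two vertical half-spaces are at distance more than $R$, then $E$ meets one of them only in compact components [NeR, EGR].

## 3 A maximum principle for inscribed balls

In this section we construct the balls and prove (1).

### 3.1 Special balls in $\mathbb M\times\mathbb R$

For $p=(\mathbf x,h)$ and $q=(\mathbf x',h')$, put
$$U=\kappa-\langle\mathbf x,\mathbf x'\rangle,\qquad V=\frac{\cosh\big(\sqrt\beta\,(h-h')\big)-1}{\beta},\qquad D=U+V.$$
These functions are nonnegative, and $V$ is periodic in $h'$ when $\kappa=-1$. In either variable,
$$\begin{aligned}\bar\nabla^2U&=(1-\kappa U)(\bar g-dh^2),& |\bar\nabla U|^2&=2U-\kappa U^2,\\ \bar\nabla^2V&=(1+\beta V)\,dh^2,& |\bar\nabla V|^2&=2V+\beta V^2 .\end{aligned}\tag{4}$$
A subscript $p$ or $q$ on a vector indicates the variable in which it differentiates.

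Fix a point $p$, a unit vector $N$ at $p$ and a number $j>0$. Define $T,\nu,m$ from $N$ as above, and set
$$\Phi=m+j,\qquad u(q)=\Phi D+cV+N_pD.\tag{5}$$
Then $u(p)=0$ and $\bar\nabla u(p)=-N$. We split $u=u_0(\mathbf x')+u_1(h')$, with $u_0=\Phi U+N_pU$ and $u_1=(\Phi+c)V+N_pV$. From (4) and the values at $p$,
$$\bar\nabla^2u_0=(\Phi-\kappa u_0)(\bar g-dh^2),\quad |\bar\nabla u_0|^2=|T|^2+2\Phi u_0-\kappa u_0^2,\quad u_1''=\Phi+c+\beta u_1.\tag{6}$$
Since $2Hc=\kappa$, we also have
$$\Phi^2+\kappa|T|^2=(\Phi-2H)^2+4Hj,\qquad (\Phi+c)^2-\beta\nu^2=\Phi^2+\kappa|T|^2+2cj.\tag{7}$$
Both quantities in (7) are positive.

**Lemma 3.1.** *Suppose that $u(q)=0$ and $D(p,q)>0$, and put $\rho=1+cu_1(q)$.*

1. *We have $\rho>0$ and $\bar\nabla u(q)=-\rho N'$ for a unit vector $N'$.*
2. *There is a linear isometry $\iota:N^\perp\to N'^\perp$ such that $-D\,X_pY_q\log D=\langle\iota X,Y\rangle$ for $X\perp N$ and $Y\perp N'$.*
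3. *On any $H$-surface through $q$ with normal $N'$, we have $\Delta u(q)=2j/\rho$.*
4. *We have $2\rho\ge(\Phi^2+\kappa|T|^2)D+2cjV$.*

**Proof:** Identify the tangent spaces at $p$ and $q$ by parallel transport along a minimizing geodesic. Let $U',V'$ be the gradients of $U,V$ at $q$. Their gradients at $p$ are $-U',-V'$. Define $M$ by $\langle MX,Y\rangle=-D\,X_pY_q\log D$. In an orthonormal frame $(E_1,E_2,\xi)$ with $E_1$ along the horizontal direction of the geodesic,
$$M=\operatorname{diag}(1-\kappa U,\,1,\,1+\beta V)-\frac1D(U'+V')\otimes(U'+V').$$
Put $z=(UV'-VU')/D$ and $\epsilon=c^2UV/D$. By (4), $\langle U'+V',z\rangle=UV(\kappa U+\beta V)/D$, and
$$Mz=(1+\epsilon)z,\qquad ME_2=E_2,\qquad \operatorname{tr}M=1+\epsilon,\qquad c^2|z|^2=(1+\epsilon)^2-1.$$
So the eigenvalues of $M$ are $1+\epsilon$, $1$, $-1$, and $M^2=\mathrm{Id}+c^2z\otimes z$. When $z=0$, this follows by continuity.

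The equation $u(q)=0$ reads $\Phi=-(cV+N_pD)/D$. Substituting it, we get
$$\bar\nabla u(q)=cz-MN,\qquad \rho=1+\epsilon-c\langle z,N\rangle .$$
Hence $\rho>0$ and $|MN-cz|^2=\rho^2$, which is (1). For $X\perp N$ we find
$$|MX|^2=|X|^2+c^2\langle z,X\rangle^2,\qquad \langle MX,N'\rangle=-c\langle z,X\rangle.$$
So the projection $\iota X$ of $MX$ to $N'^\perp$ has norm $|X|$, which is (2).

At $q$ we have $u_0=-u_1$, and (6) gives $\bar\nabla^2u=(\Phi+\kappa u_1)\bar g+c\rho\,dh^2$. The part of $\xi$ orthogonal to $N'$ has norm $|\bar\nabla u_0|/\rho$. Therefore
$$\rho\,\Delta u=2\rho(\Phi+\kappa u_1)+c\big(|T|^2-2\Phi u_1-\kappa u_1^2\big)-2H\rho^2=2j .$$
This is (3). Finally, (4) gives
$$(u_0-\Phi U)^2\le|T|^2(2U-\kappa U^2),\qquad \big(u_1-(\Phi+c)V\big)^2=\nu^2(2V+\beta V^2).$$
Drop the terms $u_0^2$, $u_1^2$ and divide by $U$, $V$ respectively:
$$(\Phi^2+\kappa|T|^2)U\le2|T|^2+2\Phi u_0,\qquad \big((\Phi+c)^2-\beta\nu^2\big)V\le2\nu^2+2(\Phi+c)u_1.$$
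These also hold when $U=0$ or $V=0$, since then $u_0=0$ or $u_1=0$. Adding them and using (7) proves the last assertion. $\square$

Let $B(p,j)$ be the component of $\{u<0\}$ having $p$ on its boundary. We call it a *ball*.

**Lemma 3.2.** *The ball $B(p,j)$ is a bounded domain of revolution about a vertical axis, and $D(p,\cdot)>0$ on $\overline{B(p,j)}\setminus\{p\}$. For $j'>j$ we have $\overline{B(p,j')}\setminus\{p\}\subset B(p,j)$, and the balls shrink to $p$ as $j\to\infty$.*

**Proof:** Let $X^\sharp$ denote the horizontal part of a vector $X$, and put
$$C=\Phi\,\mathbf x+N^\sharp .$$
Then $u_0=\kappa\Phi-\langle C,\mathbf x'\rangle$ and $\kappa\langle C,C\rangle=\Phi^2+\kappa|T|^2>0$. Moreover $\Phi>0$ if $\kappa=-1$. So $u_0$ is a proper increasing function of the distance to the point of $\mathbb M$ on the ray $\mathbb R_+C$.

If $\kappa=1$, then $\Phi+c>\sqrt\beta\,|\nu|$ by (7). So $u_1$ is, up to a constant, a positive multiple of a translate of $\cosh(\sqrt\beta\,h')$. Hence $\{u<0\}$ is connected and bounded.

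If $\kappa=-1$, then $u_1$ is a nonconstant sinusoid. The number $\min u_0+\max u_1$ is a critical value of $u$. It is not zero, by Lemma 3.1(1) and because the zeros of $D(p,\cdot)$ are translates of $p$ by periods. It is positive for large $j$, hence for all $j>0$. So $u>0$ on the slices where $u_1$ is maximal, and $B(p,j)$ is the part of $\{u<0\}$ between two consecutive such slices.

The remaining assertions follow from $\partial u/\partial j=D$. $\square$

### 3.2 The differential inequality

Let $\Sigma$ be a properly embedded $H$-surface. It separates $\mathbb M\times\mathbb R$, and $N$ points into one component $\Omega$ of the complement. For $p\in\Sigma$, we form the balls with the normal $N(p)$ and set
$$J(p)=\inf\{j>0:\ B(p,j)\cap\Sigma=\emptyset\}.$$
By (3) and (6), the Hessian of $u|_\Sigma$ at $p$ is $j\,\mathrm{Id}-S$. With Lemma 3.2, this gives $a\le J<\infty$. If $j>J(p)$, then $\overline{B(p,j)}$ meets $\Sigma$ only at $p$, and the contact is nondegenerate. This is an open condition, so $J$ is upper semicontinuous. If $J(p)>a(p)$, then $B(p,J(p))\subset\Omega$ and its boundary touches $\Sigma$ at a second point $q$.

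**Proposition 3.3.** *Let $j$ be a smooth function with $j\ge J$ near $p$ and $j(p)=J(p)>a(p)$. Then, at $p$,*
$$\Delta\log j\ge2K+2H\Big(j-\frac{a^2}{j}\Big).$$

**Proof:** Let $Z$ be the function (5) of two points of $\Sigma$, with $j$, $N$ and $\Phi$ evaluated at the first point. Then $Z\ge0$ near $(p,q)$ and $Z(p,q)=0$. Since the ball lies in $\Omega$, the normal of $\Sigma$ at $q$ is the vector $N'$ of Lemma 3.1. Unless indicated otherwise, derivatives are taken along $\Sigma$ in the first variable. Put
$$S_\pm=j\,\mathrm{Id}\pm S,\qquad w=c\nu T,\qquad v=\frac{\nabla D}{D}.$$

*Step 1: first derivatives.* By (2), (3) and (4),
$$\nabla(ND)=-A\nabla D+(\kappa D+c^2V)\nu T,\qquad \nabla V=\big(\langle T,\nabla D\rangle+\nu\,ND\big)T,\qquad \nabla\Phi=\nabla j-Aw .$$
Substitute $ND=Z-\Phi D-cV$ and use $(A+\Phi-2H)T=S_+T$. We obtain the identity
$$\nabla Z=Zw+D\,(\nabla j-S_+w)+S_-\nabla D,\tag{8}$$
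valid for every smooth $j$ and every pair of points. At $(p,q)$ it gives
$$\nabla j=S_+w-S_-v .\tag{9}$$

*Step 2: the second derivative test.* Differentiate (8) in $q$. By (9) and Lemma 3.1(2), we have $X_pY_qZ=-\langle\iota S_-X,Y\rangle$ at $(p,q)$. Let $(e_i)$ be an orthonormal basis of $T_p\Sigma$, and sum the Hessian of $Z$ over the vectors $(e_i,\rho\,\iota e_i)$. With Lemma 3.1(3), this gives
$$0\le\Delta Z-4j\rho+\rho^2\,\frac{2j}{\rho}=\Delta Z-2j\rho .\tag{10}$$

*Step 3: computation of $\Delta Z-2j\rho$.* At $(p,q)$ we have $ND=-\Phi D-cV$. So (4) and the definition of $\rho$ give
$$\nabla^2D=\mathrm{Id}+cV\big(S_--(\Phi-2H)\mathrm{Id}\big)-D\big(\kappa\,\mathrm{Id}-\kappa T\otimes T+\Phi A\big),$$
$$D|v|^2=2-(\Phi^2+\kappa)D-2c(\Phi-2H)V,\tag{11}$$
$$\rho=1+c(\Phi+c|T|^2)V+D\big(\langle v,w\rangle-c\nu^2\Phi\big).\tag{12}$$
Take the divergence of (8), using $\operatorname{div}S_\pm=\nabla j$ and (9):
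$$\frac{\Delta Z}{D}=\Delta j+\langle\nabla j,v-w\rangle-\langle S_-v,v\rangle-\langle S_+,\nabla w\rangle+\frac{\langle S_-,\nabla^2D\rangle}{D}.$$
Since $S_++S_-=2j\,\mathrm{Id}$ and $S_+S_-=(j^2-a^2)\mathrm{Id}$, equation (9) yields
$$\langle\nabla j,v-w\rangle-\langle S_-v,v\rangle-2j\langle v,w\rangle=\langle S_+w,w\rangle-\frac{|\nabla j|^2}{j}-\frac{j^2-a^2}{j}|v+w|^2 .$$
Combine these formulas, using $2\Phi-2H+c|T|^2=2j$ for the terms in $V$:
$$\frac{\Delta Z-2j\rho}{D}=j\,\Delta\log j-(j^2-a^2)\Big(\frac{|v+w|^2}{j}+\frac{2cV}{D}\Big)-\mathcal R,$$
where
$$\mathcal R=\langle S_+,\nabla w\rangle-\langle S_+w,w\rangle-2c\nu^2j\Phi+\langle S_-,\kappa\,\mathrm{Id}-\kappa T\otimes T+\Phi A\rangle .$$
Write $b=|T|^2$ and $\sigma=\langle ST,T\rangle$. From (2) and (3),
$$\begin{aligned}
\langle S_+,\nabla w\rangle&=c\nu^2\big(2jm+2a^2+c(jb+\sigma)\big)-c\big((m+cb)(jb+\sigma)+j\sigma+a^2b\big),\\
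\langle S_+w,w\rangle&=c^2\nu^2(jb+\sigma),\\
\langle S_-,\kappa\,\mathrm{Id}-\kappa T\otimes T+\Phi A\rangle&=\kappa(2j-jb+\sigma)+(m+j)\big(2jm-2a^2+c(jb-\sigma)\big),\\
K&=m^2-a^2+c(mb-\sigma)+\kappa\nu^2 .
\end{aligned}$$
With $2m+cb=2H$, $2Hc=\kappa$ and $b+\nu^2=1$, these give
$$\mathcal R=2jK+2(j^2-a^2)(H-c\nu^2).$$
Hence (10) becomes
$$\Delta\log j\ge2K+\frac{j^2-a^2}{j^2}\,(2Hj+\mathcal P),\qquad \mathcal P=|v+w|^2+2cj\Big(\frac VD-\nu^2\Big).$$

*Step 4: the sign of $\mathcal P$.* Eliminate $|v|^2$ and $\langle v,w\rangle$ by (11) and (12), and use $2c\Phi+c^2|T|^2=2cj+\kappa$. We get
$$D\,\mathcal P=2\rho-(\Phi^2+\kappa|T|^2)D-2cjV .$$
This is nonnegative by Lemma 3.1(4). $\square$

We can now prove the main result of this section.

**Theorem 1.** *Let $\Sigma$ be a properly embedded $H$-surface such that $Q$ has no zeros and the metric $|Q|$ is complete. Then $J=a$. Moreover, a unit vector $e_1$ with $Se_1=ae_1$ satisfies*
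$$e_1(a)=2ac\nu\langle T,e_1\rangle .\tag{13}$$

**Proof:** The universal cover of $(\Sigma,|Q|)$ is the Euclidean plane, with Laplacian $\Delta_0=a^{-1}\Delta$. Put $f=\log(J/a)\ge0$. Suppose a smooth function $\phi$ touches $f$ from above at a point where $f>0$. By Proposition 3.3, at that point
$$\Delta_0\phi\ge4H\sinh f\ge2Hf^2 .$$
On a disc of radius $r_0$, the function $\phi=12r_0^2/\big(H(r_0^2-r^2)^2\big)$ satisfies $\Delta_0\phi\le2H\phi^2$ and blows up at the boundary. So $f-\phi$ has no positive maximum, and $f\le12/(Hr_0^2)$ at the centre. Letting $r_0\to\infty$ gives $J=a$.

Now take $j=a$ in the definition of $Z$, so that $Z\ge0$ near the diagonal. Fix $q$, and move $p$ by arclength $t$ along the integral curve of $e_1$ through $q$. Since $S_-e_1=0$, equation (8) reads
$$\frac{dZ}{dt}=Z\langle w,e_1\rangle+D\big(e_1(a)-2a\langle w,e_1\rangle\big).\tag{14}$$
Hence $Z=\frac{t^3}{6}\big(e_1(a)-2a\langle w,e_1\rangle\big)(q)+o(t^3)$. As $Z\ge0$ for both signs of $t$, we obtain (13). $\square$

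## 4 Delaunay surfaces and embedded tori

In this section we determine the surfaces that satisfy (13), and we decide which of them are embedded tori.

### 4.1 Integration of the compatibility equations

Choose coordinates with $Q=(dx+i\,dy)^2$. Then $g=\lambda^2(dx^2+dy^2)$, $a=\lambda^{-2}$ and $e_1=\partial_x/\lambda$. Put $e_2=\partial_y/\lambda$ and $T=T_1e_1+T_2e_2$. Condition (13) becomes $(\log\lambda)_x=-c\nu h_x$. We introduce
$$G=\frac1\lambda+\lambda\Big(H+\frac c2|T|^2\Big),\qquad k=\frac1\lambda-\lambda\Big(H+\frac c2|T|^2\Big),\qquad \Gamma=(\log\lambda)_y+c\nu h_y,$$
and the complex functions $\zeta=T_2+i\nu$ and $\mu=\Gamma-iG$. By definition,
$$T_1^2+|\zeta|^2=1,\qquad G^2-k^2=4H+2c(1-\nu^2),\qquad G>0 .\tag{15}$$

**Lemma 4.1.** *An $H$-surface satisfying (13) solves*
$$\begin{aligned}
\zeta_x&=T_1\mu,&\mu_x&=-2cT_1\zeta,&(T_1)_x&=-\operatorname{Re}(\mu\bar\zeta),&k_x&=0,\\
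\zeta_y&=ik\zeta,&\mu_y&=ik\mu,&(T_1)_y&=0,&k_y&=\tfrac12\operatorname{Im}(\mu^2+2c\zeta^2).
\end{aligned}\tag{16}$$
*Conversely, initial values satisfying (15) determine a solution of (16) on $\mathbb R^2$, and hence a complete $H$-surface satisfying (13).*

**Proof:** Under (13), the last two equations of (2) read
$$\begin{aligned}(T_1)_x&=G\nu-\Gamma T_2,&(T_2)_x&=\Gamma T_1,&\nu_x&=-GT_1,\\ (T_1)_y&=0,&(T_2)_y&=-k\nu,&\nu_y&=kT_2 .\end{aligned}$$
Differentiating the definitions of $G$, $k$ and $\Gamma$, we get
$$G_x=2c\nu T_1,\qquad k_x=0,\qquad G_y=-k\Gamma,\qquad k_y=2c\nu T_2-G\Gamma,$$
$$\Gamma_x=c(\nu_xh_y-\nu_yh_x)=-2cT_1T_2 .$$
By the Gauss equation,
$$\Gamma_y=\lambda^2\big(c\operatorname{div}(\nu T)-K\big)=-\lambda^2\big(\det A+c\langle AT,T\rangle\big)=kG .$$
These equations are (16).

Conversely, the two flows in (16) commute. They preserve (15) and the quantity $I=|\mu|^2+2c|\zeta|^2$. So solutions are bounded and exist on $\mathbb R^2$. The function $\lambda=2/(G+k)$ lies between two positive constants, and (16) gives
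$$(\log\lambda)_x=-c\nu\lambda T_1,\qquad (\log\lambda)_y=\Gamma-c\nu\lambda T_2.$$
Define $A$ by (3), with $S=dx^2-dy^2$. Reading the computation backwards gives (2). $\square$

**Definition 4.2.** For $\theta\in[0,\frac\pi2]$ and $k_0\ge0$, the *Delaunay surface* $\mathcal D(\theta,k_0)$ is the $H$-surface with initial values
$$T_1=\sin\theta,\qquad \zeta=\cos\theta,\qquad k=k_0,\qquad \mu=-iG_0,\qquad\text{where } G_0=\sqrt{k_0^2+4H+2c}.$$

**Proposition 4.3.** *Up to translations of $\mathbb R^2$ and the reflection $h\mapsto-h$, every solution of (15) and (16) is that of some $\mathcal D(\theta,k_0)$. It is periodic in $x$ and in $y$.*

**Proof:** The function $W=\mu^2+2c\zeta^2$ satisfies $W_x=0$ and $W_y=2ikW$. By (15),
$$\tfrac12(I-\operatorname{Re}W)=G^2+2c\nu^2\ge4H+2c.$$
On the other hand, choosing $t$ with $e^{it}\mu$ real shows that
$$\tfrac12(I-|W|)=\min_t\Big[(\operatorname{Im}e^{it}\mu)^2+2c(\operatorname{Im}e^{it}\zeta)^2\Big]\le\max(2c,0)<4H+2c .$$
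Hence $W=-|W|e^{2i\vartheta(y)}$ with $W\neq0$ and $\sup|\vartheta|<\frac\pi2$. Moreover
$$\vartheta'=k,\qquad \vartheta''=-\tfrac12|W|\sin2\vartheta.$$
So $\vartheta$ is an oscillating pendulum, possibly at rest. After a translation, $\vartheta(0)=0$ and $k(0)\ge0$. Then
$$(\zeta,\mu)(x,y)=e^{i\vartheta(y)}(\zeta,\mu)(x,0),\tag{17}$$
and the solution is periodic in $y$.

On the line $y=0$ we have $\operatorname{Im}W=0$, that is, $\Gamma G=2c\nu T_2$. Hence $\alpha=T_2/G$ is constant there, and
$$\Gamma=2c\alpha\nu,\qquad (T_1)_x=(1-2c\alpha^2)G\nu,\qquad \nu_x=-GT_1 .$$
By (15), $2c\alpha^2<1$ and $G$ is bounded away from zero. So $(T_1,\nu)$ runs periodically around an ellipse, which may be a point. The reflection $h\mapsto-h$ changes the signs of $T_1$ and $\zeta$, so we may assume $\alpha\ge0$. It remains to place the origin where $\nu=0$ and $T_1\ge0$. $\square$

**Proposition 4.4.** *The surface $\mathcal D(0,k_0)$ is a rotational unduloid or cylinder. For $\theta>0$, the surface $\mathcal D(\theta,k_0)$ is an immersed annulus. It is symmetric with respect to a vertical plane $P=\gamma\times\mathbb R$, where $\gamma$ is a geodesic of $\mathbb M$, and it is invariant under a translation along $P$. If $\kappa=-1$, it is properly embedded. If $\kappa=1$ and $H>\frac12$, it lifts to a proper embedding in the universal cover of $(\mathbb S^2\setminus\{\text{poles of }\gamma\})\times\mathbb R$.*

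**Proof:** Take $j=a$. By (13) and (14), the function $\lambda Z(p,\cdot)$ does not depend on $x$. Hence the ball $B(p,a)$ and the vector $\lambda C=\lambda(\Phi\mathbf x+N^\sharp)$ depend only on $y$.

If $\theta=0$, the data do not depend on $x$. So the surface is invariant under a one-parameter group which preserves these balls, that is, under rotations. Since $T_2=\cos\vartheta>0$, the height is monotone along the profile curve, and the surface is embedded.

Let $\theta>0$. By (3), $C_y\equiv\frac2\lambda e_2^\sharp$ modulo $C$ and $\mathbf x$. Hence
$$\det(C,C_y,\mathbf x)=\pm\frac{2T_1}{\lambda}.\tag{18}$$
So $C$ and $C_y$ span a plane $\Pi_y$ which depends only on $y$.

Let $x_-<0<x_+$ be consecutive zeros of $T_1$. The reflection across the line $x=x_\pm$, together with $T_1\mapsto-T_1$, preserves the solution of (16). It is therefore induced by the reflection in a vertical plane. This reflection fixes $\lambda C(y)$ for every $y$. So $\Pi_y=\Pi$ is constant, and both mirrors equal $P=(\Pi\cap\mathbb M)\times\mathbb R$. The immersion thus has period $2(x_+-x_-)$ in $x$. A period in $y$ is induced by an isometry which preserves $\xi$, the orientation and each side of $P$. This is a translation along $P$.

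Assume now that $\kappa=-1$ or $H>\frac12$. Then $\Phi>0$. Let $\ell$ be a linear form with kernel $\Pi$. On the strip $x_-<x<x_+$, we have $\ell(\mathbf x)\ne0$ by (18), and so $\ell(N^\sharp)=-\Phi\,\ell(\mathbf x)\ne0$. Thus the strip lies on one side of $P$ and avoids the poles. Its orthogonal projection to the universal cover $\mathbb R^2$ of $P$ is a local diffeomorphism.

The two boundary curves lie in $P$. By (17), the direction of each varies in an arc shorter than $\pi$. So they are simple proper curves, invariant under the same nonzero translation. Counting preimages by degree shows that the open strip projects injectively onto the region strictly between them. In particular, the image of $x=0$ separates the two curves. Hence the strip and its mirror image form a properly embedded annulus. $\square$

### 4.2 Application: the embedded tori of $\mathbb S^2\times\mathbb R$

**Theorem 2.** *Up to isometry, the embedded tori of constant mean curvature $H>0$ in $\mathbb S^2\times\mathbb R$ are:*

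1. *the rotational torus $\mathcal D(\frac\pi2,0)$;*
2. *one unduloid $\mathcal D(\frac\pi2,k_0)$ with $n$ lobes, for each integer $n\ge2$ such that*
$$\cot\frac{\pi}{2n}<2H<\sqrt{n^2-1}.$$

*In particular, for $0<H\le\frac12$ the rotational torus is the only one.*

**Proof:** Let $\Sigma$ be an embedded $H$-torus. By (F1), $Q\not\equiv0$, so $Q$ has no zeros. By Theorem 1 and Proposition 4.3, $\Sigma$ is the image of some $\mathcal D(\theta,k_0)$. Along $x=0$ we have $h_y=\lambda\cos\theta\cos\vartheta$. As $h$ is bounded, $\theta=\frac\pi2$.

If $k_0=0$, the data do not depend on $y$. Then $\Sigma$ is the rotational torus, which is known to be embedded [PR].

Let $k_0>0$. At $(x_+,0)$ we have $T_2=\Gamma=0$ and $G=G_1:=\sqrt{k_0^2+4H}$. By (15) and (17), along the line $x=x_+$,
$$|\nu|=\cos\vartheta,\qquad k^2=k_0^2-G_0^2\sin^2\vartheta,\qquad \lambda=\frac{G_1\cos\vartheta-k}{2H+c\sin^2\vartheta}.$$
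So the image of this line in $P$ is locally a graph over the equator $\gamma$. It has one maximum in each period, and the period is $L=\oint\lambda\cos\vartheta\,dy$. It is a component of the transversal intersection $\Sigma\cap P$, hence a simple closed curve. Therefore it winds exactly once, and $L=2\pi/n$ for an integer $n$.

The term containing $k\,dy=d\vartheta$ does not contribute to $L$. Put $\epsilon=k_0^2/G_0^2\in(0,1)$, and substitute $\sin\vartheta=\sqrt\epsilon\sin\chi$, so that $dy=d\chi/(G_0\cos\vartheta)$. Then substitute $2H\tan\psi=\sqrt{4H^2+\epsilon}\,\tan\chi$. We obtain
$$L=\frac1{\sqrt{1+4H^2}}\int_0^{2\pi}\sqrt{1-\frac{4H^2\epsilon\sin^2\psi}{4H^2+\epsilon\cos^2\psi}}\;d\psi .$$
As $k_0$ goes from $0$ to $\infty$, $\epsilon$ increases from $0$ to $1$. Meanwhile $L$ decreases strictly from $2\pi/\sqrt{1+4H^2}$ to $4\arctan\frac1{2H}$. So $L=2\pi/n$ has a solution exactly when $n$ satisfies the stated inequalities, and the solution is unique.

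These inequalities force $n\ge2$ and $H>\frac12$. Conversely, when they hold, the embedding of Proposition 4.4 descends to an embedded torus. $\square$

**Remark 1.** The existence of the tori in (2) is due to Manzano and Torralbo [MT1]. The new part of Theorem 2 is that there are no others.

## 5 Properly embedded annuli

In this section we show that Theorem 1 applies to every properly embedded annulus. Let $E\cong\mathbb S^1\times[0,\infty)$ be a properly embedded $H$-surface.

### 5.1 Annular ends

When $\kappa=-1$ and $\gamma$ is a geodesic of $\mathbb H^2$, we let $s$ be the arclength coordinate of the orthogonal projection to $\gamma$. A *window* is a set $E\cap\{t\le\varphi\le t+1\}$, where $\varphi$ is one of $h$, $-h$, $s$. We require that $\varphi\to+\infty$ along $E$ and that $\varphi<t$ on $\partial E$.

**Lemma 5.1.** *There is a sequence of windows of uniformly bounded diameter which leaves every compact set. If the function $s$ is used, then $E$ stays at bounded distance from $\gamma\times\mathbb R$.*

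**Proof:** If $E$ has bounded projection to $\mathbb M$, take $\varphi=h$ or $\varphi=-h$. Otherwise $\kappa=-1$, and the projection accumulates at an ideal point $e$. Let $\gamma$ end at $e$, with $s$ increasing towards $e$. We take all half-spaces with boundary transversal to $E$ and $\partial E$. By (F2):

$(*)$ *A point of $E$ at depth more than $R$ in a vertical or horizontal half-space can be joined, inside $E$ and that half-space, to $\partial E$ or to infinity.*

*Step 1: confinement.* By $(*)$, $E$ has a noncompact component in every small vertical half-space around $e$. Let $W_0$ be a vertical half-space whose closure at infinity misses $e$. By (F3), all components of $E\cap W_0$ are compact. So by $(*)$, the points of $E$ at depth more than $R$ in $W_0$ form a bounded set, which is empty if $W_0\cap\partial E=\emptyset$. It follows that $s\to+\infty$ along $E$, and that $E$ stays at bounded distance from $\gamma\times\mathbb R$.

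If $h$ is bounded on $E$, take $\varphi=s$. Otherwise we may assume $\sup_Eh=+\infty$.

*Step 2: linking.* Let $\mathcal T=\{|s-s_0|<R,\ |h-h_0|<R\}$, and assume $\partial E\subset\{s<s_0-R\}$. We claim that the projection of any loop of $E\setminus\mathcal T$ to the $(s,h)$-plane has winding number zero about $(s_0,h_0)$.

The tube $\mathcal T$ surrounds the geodesic $\delta=\{s=s_0,\ h=h_0\}$, and $E\cap\mathcal T$ is bounded. Suppose a component of $E\cap\mathcal T$ has nonzero intersection number with $\delta$. Then it separates the two ends of $\mathcal T$. Slide the $H$-sphere along $\delta$, starting from the side into which $N$ points. At the first contact with this component, the maximum principle shows that $E$ lies in the sphere, which is absurd.

So all these intersection numbers vanish, and null-homologous cycles have winding number zero. The claim follows, because $\partial E$ generates $H_1(E)$ and has winding number zero.

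*Step 3: monotonicity.* We claim that, if $h(q)$ is large, no point $p\in E$ satisfies
$$s(p)\ge s(q)+6R\quad\text{and}\quad h(p)\le h(q)-6R .\tag{19}$$
Suppose $p$ exists, and take $(s_0,h_0)=(s(q)+3R,\,h(q)-3R)$. Call *left*, *top*, *right* and *bottom* the four half-spaces
$$\{s<s_0-R\},\quad \{h>h_0+R\},\quad \{s>s_0+R\},\quad \{h<h_0-R\}.$$
The curve $\partial E$ lies on the left and at the bottom. By $(*)$, we can join $q$ to $\partial E$ on the left, $q$ to infinity at the top, and $p$ to infinity on the right. The last two paths can be connected on the right, since $s\to+\infty$.

If $p$ can be joined to $\partial E$ at the bottom, these paths form a loop with winding number $\pm1$. This contradicts Step 2. Otherwise $p$ is joined to infinity at the bottom. Now increase $s_0$ until a fixed path from $p$ to $q$ lies on the left. The rays from $q$ and $p$, connected again on the right, give the same contradiction.

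*Step 4: conclusion.* By Step 3, $h\to+\infty$ along $E$. So (19) is impossible for all $q$ outside a compact set. Take $q_1$ far out, and $q_2\in E$ with $(s+h)(q_2)=(s+h)(q_1)+60R$. One of the two coordinates, say $\varphi$, increases by at least $30R$ from $q_1$ to $q_2$. The other, say $\varphi'$, increases by at most $30R$. On the window with $t=\varphi(q_1)+12R$, Step 3 gives
$$\varphi'(q_1)-6R<\varphi'<\varphi'(q_2)+6R.$$
So its diameter is uniformly bounded. $\square$

**Proposition 5.2.** *A neighbourhood of infinity in $E$ is conformally a flat half-cylinder, on which $Q$ is bounded.*

**Proof:** Consider a window $\mathcal W=E\cap\{t\le\varphi\le t+1\}$ from Lemma 5.1. The letter $C$ now denotes constants independent of the window. The level sets of $\varphi$ are totally geodesic, and $X=\bar\nabla\varphi/|\bar\nabla\varphi|^2$ is a Killing field. Near $\mathcal W$ we have $1\le|X|\le C$ and $|\bar\nabla X|\le C$. Write $X=X^\top+fN$, so that $X^\top=|X|^2\nabla\varphi$ and $\operatorname{div}X^\top=2Hf$.

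*Step 1: flux.* Close $\partial E$ with a fixed compact chain. Since $E$ is embedded, the resulting cycle bounds a locally finite $3$-chain of bounded multiplicity. Normalize the multiplicity to vanish near infinity in $\{\varphi\le t+1\}$.

Let $t'\in[t,t+1]$ be a regular value. By the divergence theorem, the integral of $|X|^2|\nabla\varphi|$ over $E\cap\{\varphi=t'\}$ equals a constant plus $2H$ times the flux of $X$ through the corresponding section of the $3$-chain. This section has bounded diameter. So the coarea formula gives
$$\int_{\mathcal W}|\nabla\varphi|^2\le C.\tag{20}$$

*Step 2: area and curvature.* Let $\chi=\chi(\varphi)\in[0,1]$ be a cutoff supported in $\mathcal W$, equal to $1$ for $t+\frac15\le\varphi\le t+\frac45$, with $|\chi'|\le C$. Put
$$I_0=\int\chi^2,\qquad I_2=\int\chi^4|A|^2.$$
We have $1\le f^2+C|\nabla\varphi|^2$ and
$$2Hf^2=\operatorname{div}(fX^\top)+\langle AX^\top,X^\top\rangle-\langle\bar\nabla_{X^\top}X,N\rangle .$$
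Multiply by $\chi^2$, integrate and use (20):
$$I_0\le C\big(1+\sqrt{I_0}+\sqrt{I_2}\big).\tag{21}$$

For almost every $r\in(0,1)$, the set $F_r=\{\chi^4\ge r\}$ is a compact surface of genus zero. Its boundary curves are simple closed curves in level sets of $\varphi$. By Meusnier's formula, their curvature $\varkappa$ in $\mathbb M\times\mathbb R$ satisfies $|\varkappa|\le C|A|/|\nabla\varphi|$. By Fenchel's inequality, $\int(|\varkappa|+1)\ge2\pi$ on each of them, which bounds their number. Hence the Gauss–Bonnet formula gives
$$-\int_{F_r}K\le C\int_{\partial F_r}\frac{|A|+1}{|\nabla\varphi|}.$$
Integrating in $r$ yields $-\int\chi^4K\le C\int\chi^3(|A|+1)$. Since $|A|^2=4H^2-2K+2\kappa\nu^2$, we get $I_2\le C(I_0+\sqrt{I_0I_2})$, and so $I_2\le CI_0$. With (21), it follows that $I_0+I_2\le C$. In particular,
$$\int_{\{\chi=1\}}a\le C.$$

*Step 3: essential annuli.* By the last bound, (20) and the coarea formula, there are regular values $t_1\in(t+\frac15,t+\frac25)$ and $t_2\in(t+\frac35,t+\frac45)$ whose level curves have total length at most $C$ in the metric $|Q|$. Some component of $E\cap\{t_1\le\varphi\le t_2\}$ has an essential boundary curve on each level. Fill its other boundary curves with discs of $E$ to obtain an essential annulus $\mathcal A$.

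On each disc, Carleman's inequality gives $4\pi\int|Q|\le\big(\oint|Q|^{1/2}\big)^2$. Hence $\int_{\mathcal A}|Q|\le C$. Extend $\varphi$ by constants over the discs. Then (20) shows that the conformal modulus of $\mathcal A$ is at least $1/C$.

*Step 4: conclusion.* Infinitely many of these annuli are disjoint. So the end has infinite modulus, and it is conformally a half-cylinder in $\mathbb C/2\pi\mathbb Z$.

Uniformize $\mathcal A$ by a horizontal strip modulo $2\pi$. By the mean value inequality, the coefficient of $Q$ in this coordinate is at most $C$ on the core circle. The inclusion of $\mathcal A$ in the half-cylinder lifts to a univalent function $\psi$ with $\psi(\cdot+2\pi)=\psi\pm2\pi$. By Koebe's distortion theorem, $|\psi'|\ge1/C$ on the core.

Thus the coefficient of $Q$ on the half-cylinder is at most $C$ along a divergent sequence of essential curves. By the maximum principle, it is bounded. $\square$

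### 5.2 Characterization of the Delaunay surfaces

**Theorem 3.** *Let $\Sigma$ be a properly embedded annulus of constant mean curvature $H>0$ in $\mathbb S^2\times\mathbb R$, or $H>\frac12$ in $\mathbb H^2\times\mathbb R$. Then $\Sigma$ is congruent to $\mathcal D(\theta,k_0)$ for some $\theta\in[0,\frac\pi2]$ and $k_0\ge0$. In particular, $\Sigma$ is periodic and has a vertical plane of symmetry.*

*In $\mathbb H^2\times\mathbb R$, every $\mathcal D(\theta,k_0)$ is a properly embedded annulus, and it stays at bounded distance from a geodesic.*

**Proof:** Apply Proposition 5.2 to both ends. Then $\Sigma$ is conformally $\mathbb C/2\pi\mathbb Z$, and the coefficient of $Q$ is a bounded holomorphic function. So it is constant, and it is not zero by (F1). Hence $Q$ has no zeros and $|Q|$ is complete. Theorem 1 and Proposition 4.3 show that $\Sigma$ is a Delaunay surface.

The remaining assertions follow from Proposition 4.4. Indeed, the translation orbits in the flat totally geodesic plane $P$ lie on geodesics. $\square$

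**Remark 2.** The parameter $\theta$ measures the tilt. The value $\theta=0$ gives the rotational unduloids of [HH, PR], and $\theta=\frac\pi2$ gives the horizontal unduloids of [MT1]. The surfaces with $k_0=0$ are tubes invariant under a one-parameter group. In $\mathbb S^2\times\mathbb R$, we have not determined which of the annuli with $0<\theta<\frac\pi2$ are embedded.
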